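\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title[Convex sets as bilinear Fourier multipliers]
{Convex sets and functions of bounded variation as bilinear Fourier multipliers on weighted $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the indicator function of every convex subset of the plane is a bilinear Fourier multiplier from $L^{p_1}(\R)\times L^{p_2}(\R)$ to $L^p(\R)$ whenever $1<p_1,p_2,p<\infty$ and $1/p=1/p_1+1/p_2$, with a bound independent of the set. This range is optimal. The same holds for all symbols of bounded variation along decreasing curves, and for these the estimate extends to $p>2/3$. Weighted estimates are also obtained. The results rest on a new inequality which bounds the associated trilinear form by the integral of a product of three variational Carleson functions.
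\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $\cS_0$ be the space of functions $f$ on $\R$ with $\widehat f\in C_c^\infty(\R)$, and put $e(s):=e^{2\pi is}$. A bounded measurable function $m$ on $\R^2$ defines the bilinear multiplier operator
$$B_m(f_1,f_2)(x):=\iint m(\xi_1,\xi_2)\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\,e(x(\xi_1+\xi_2))\,d\xi_1d\xi_2\qquad(f_1,f_2\in\cS_0).$$
If $m=\one_\Omega$, we write $B_\Omega$. The exponents $p_1,p_2,p$ are always related by $1/p=1/p_1+1/p_2$.

For $\xi,\xi'\in\R^2$ write $\xi\preceq\xi'$ if $\xi_1'\le\xi_1$ and $\xi_2\le\xi_2'$. A set $\Omega\subset\R^2$ is \emph{monotone} if $\xi\in\Omega$ and $\xi\preceq\xi'$ imply $\xi'\in\Omega$. The region above the graph of any nondecreasing function is an example. Let $V(\R^2)$ be the space of functions $m:\R^2\to\C$ with
$$\|m\|_V:=\sup|m|+\sup_{z_0\preceq\dots\preceq z_n}\sum_{l=1}^n|m(z_l)-m(z_{l-1})|<\infty .$$
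Up to a reflection, these are the functions of bounded variation in the sense of Arzel\`a. The indicator of a monotone set has norm at most $2$.

Our main result is the following.

\begin{thA}
Let $1<p_1,p_2,p<\infty$. Suppose that $m$ is the indicator function of a convex set in $\R^2$, or that $\|m\|_V\le1$.

$(i)$ There is a constant $C$, depending only on $p_1$ and $p_2$, such that
$$\|B_m(f_1,f_2)\|_p\le C\|f_1\|_{p_1}\|f_2\|_{p_2}\qquad(f_1,f_2\in\cS_0).$$

$(ii)$ Put $p_3:=p'$, and let $1<q_j<\min(2,p_j)$ $(j=1,2,3)$ satisfy $\frac1{q_1}+\frac1{q_2}+\frac1{q_3}<2$. Let $w_j\in A_{p_j/q_j}(\R)$ be Muckenhoupt weights with $w_1^{1/p_1}w_2^{1/p_2}w_3^{1/p_3}=1$. Then $B_m$ is bounded from $L^{p_1}(w_1)\times L^{p_2}(w_2)$ to $L^p(w_1^{p/p_1}w_2^{p/p_2})$, with a bound independent of $m$.
\end{thA}

For the class of convex sets the range in $(i)$ cannot be enlarged. Indeed, if $P$ is the Riesz projection, the half-planes $\{\xi_1>0\}$, $\{\xi_2>0\}$ and $\{\xi_1+\xi_2>0\}$ give the operators $(Pf_1)f_2$, $f_1Pf_2$ and $P(f_1f_2)$. These require $1<p_1<\infty$, $1<p_2<\infty$ and $p>1$, respectively.

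We recall the earlier results which Theorem A extends, and the one which it uses.

Convex subsets of the line are intervals. Their indicators are uniformly bounded multipliers on $L^p(\R)$, $1<p<\infty$, and hence so are the functions of bounded variation. This is the starting point of the Marcinkiewicz theorem, of its extension to bounded $q$-variation by R.~Coifman, J.-L.~Rubio de Francia and S.~Semmes \cite{CRS}, and of the weighted theorem of S.~Kr\'ol \cite{Kr}, in which the classes $A_{p/q}$ appear. In the plane the corresponding linear statement fails for the disc, by C.~Fefferman's theorem \cite{Fe}. The bilinear problem lies between these two. Already for half-planes it contains the theorem of M.~Lacey and C.~Thiele on the bilinear Hilbert transform.

\begin{theorem}[\cite{LT}]\label{LT}
Let $\Omega$ be a half-plane whose boundary is not parallel to any of the lines $\xi_1=0$, $\xi_2=0$, $\xi_1+\xi_2=0$. Then $B_\Omega:L^{p_1}\times L^{p_2}\to L^p$ for $1<p_1,p_2\le\infty$ and $2/3<p<\infty$.
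\end{theorem}

Bounds which are uniform in the direction of the boundary were obtained by C.~Thiele \cite{Th}, L.~Grafakos and X.~Li \cite{GL1}, and X.~Li \cite{Li}. They were extended by G.~Uraltsev and M.~Warchalski \cite{UW} to a range containing that of Theorem~A$(i)$. A closed convex curve must pass through all three degenerate directions, and this is the main difficulty in the following result of Grafakos and Li.

\begin{theorem}[\cite{GL2}]\label{GL}
If $\Omega$ is the unit disc, then $B_\Omega:L^{p_1}\times L^{p_2}\to L^p$ in the local $L^2$ range $2\le p_1,p_2,p'<\infty$.
\end{theorem}

Further cases are known for local $L^2$ exponents. C.~Demeter and S.~Z.~Gautam \cite{DG} treated a lacunary polygon. O.~Saari and C.~Thiele \cite{ST}, motivated by the problem for general convex sets, treated paraproducts associated with an exponential curve and with multi-lacunary sequences. J.~Chen, M.~Hsu and F.~Y.-H.~Lin \cite{CHL} allowed singularities on Lipschitz curves which stay away from the degenerate directions. To the best of our knowledge, the problem for general convex sets was open even in the local $L^2$ range, and Theorem~A$(i)$ is new for the disc outside that range.

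For an interval $I$ let $S_I$ be the Fourier projection onto $I$. For $1\le r<\infty$ set
$$\cV_rf(x):=\sup_{\cI}\Big(\sum_{I\in\cI}|S_If(x)|^r\Big)^{1/r},$$
where $\cI$ runs over the finite families of disjoint bounded intervals. For fixed $\cI$ these are the modified Littlewood--Paley functions of \cite{RdF} and \cite{Kr}. With the supremum, $\cV_r$ is the variational Carleson operator. The next theorem is due to R.~Oberlin, A.~Seeger, T.~Tao, C.~Thiele and J.~Wright for $w=1$, and to F.~Di Plinio, Y.~Do and G.~Uraltsev in general.

\begin{theorem}[\cite{OSTTW}, \cite{DDU}]\label{VC}
Let $2<r<\infty$, $r'<s<\infty$ and $w\in A_{s/r'}(\R)$. Then $\cV_r$ is bounded on $L^s(w)$.
\end{theorem}

We deduce Theorem A from Theorem \ref{VC} and the following inequality, which is the new ingredient of the paper.

\begin{thB}
Let $1\le r_1,r_2,r_3<\infty$ and $\frac1{r_1}+\frac1{r_2}+\frac1{r_3}>1$. There is a constant $C$, depending only on $r_1,r_2,r_3$, such that
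\begin{equation}\label{main}
\Big|\int_\R B_m(f_1,f_2)\,f_3\,dx\Big|\le C\int_\R\cV_{r_1}f_1\;\cV_{r_2}f_2\;\cV_{r_3}f_3\,dx\qquad(f_1,f_2,f_3\in\cS_0)
\end{equation}
in each of the following cases:

$(i)$ $\|m\|_V\le1$;

$(ii)$ $m$ is the indicator function of a convex set.
\end{thB}

No regularity of the boundary is assumed in Theorem B. For instance, part $(i)$ covers every staircase paraproduct $\sum_lS_{(x_l,x_{l+1})}f_1\cdot S_{(y_l,\infty)}f_2$ with finite increasing sequences $(x_l)$ and $(y_l)$.

The proof of Theorem B is elementary. Its scheme is that of L.~C.~Young's estimate for Stieltjes integrals \cite{Yo}: we cut the frequency axis at about $2^n$ points at stage $n$, and each cut costs $2^{-n(1/r_1+1/r_2+1/r_3)}$. The cuts depend on the spatial variable and are organised in trees, as in \cite{LT}. The cost of one cut is estimated by telescoping and integration by parts. Such arguments are familiar from the work on uniform estimates \cite{Th}, \cite{MTT}, \cite{UW}. Variation norms were applied to bilinear multipliers in \cite{DMT} and \cite{ST}, and weighted bounds for a fixed bilinear Hilbert transform can be found in \cite{CDO}.

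Section 2 contains the proofs of Theorems B and A, except for one lemma, whose proof is postponed to Section 3. In Section 4 we prove Theorem C, which extends the estimate for $m\in V(\R^2)$ to all $p>2/3$.

\section{Proofs of Theorems B and A}

Fix $r_1,r_2,r_3$ as in Theorem B and put $\rho:=\sum_j1/r_j>1$. With Section 4 in mind, we take nonzero functions $f_1,f_2\in\cS_0$ and $f_3\in L^2(\R)$ with $\widehat{f_3}\in C^\infty(\R)$. We put $V_j:=\cV_{r_j}f_j$ and assume that $V_3$ is finite almost everywhere. The functions $V_j$ are positive and lower semicontinuous, so $0<\inf_JV_j<\infty$ for every bounded interval $J$. We write
$$\Lambda_m:=\int B_m(f_1,f_2)f_3\,dx=\iint m(\xi_1,\xi_2)\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\widehat{f_3}(-\xi_1-\xi_2)\,d\xi_1d\xi_2 .$$

Let $\Omega$ be a monotone set different from $\emptyset$ and $\R^2$, and define
$$a_1(t):=\sup\{\xi_1:(\xi_1,t-\xi_1)\in\Omega\},\qquad a_2(t):=t-a_1(t),\qquad a_3(t):=-t .$$
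Monotonicity shows that $a_1$ is finite and that $0\le a_1(t+s)-a_1(t)\le s$ for $s\ge0$. Thus each $a_j$ is monotone and $1$-Lipschitz, and $a_1+a_2+a_3=0$. Off the Lipschitz curve $\{(a_1(t),a_2(t))\}$, the set $\Omega$ coincides with $\{\xi_1<a_1(\xi_1+\xi_2)\}$. We may assume that $a_1$ and $a_2$ are increasing bijections of $\R$. To see this, replace $a_1(t)$ by $(1-2\varepsilon)a_1(t)+\varepsilon t$ and let $\varepsilon\to0$ in $\Lambda_{\one_\Omega}$.

If $\xi_1=a_1(t_1)$, $\xi_2=a_2(t_2)$ and $t_3=\xi_1+\xi_2$, then $t_3$ lies between $t_1$ and $t_2$. Moreover, up to a null set, $\xi\in\Omega$ if and only if $t_1<t_2$.

For $x\in\R$ let $\mu_j^x$ be the nonatomic measure such that $\mu_j^x(\sigma)=S_{a_j(\sigma)}f_j(x)$ for bounded intervals $\sigma$. Then
\begin{equation}\label{mod}
d\mu_j^x(t)=e(xa_j(t))\,d\mu_j^0(t).
\end{equation}
Put $o_j(x,\sigma):=\sup|\mu_j^x(\sigma')|$, where $\sigma'$ runs over the subintervals of $\sigma$. Integration by parts gives, for Lipschitz functions $\phi$,
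\begin{equation}\label{parts}
\Big|\int_\sigma\phi\,d\mu_j^x\Big|\le\big(\sup_\sigma|\phi|+\operatorname{Var}_\sigma\phi\big)\,o_j(x,\sigma).
\end{equation}
Combining \eqref{mod} and \eqref{parts}, we get
\begin{equation}\label{move}
o_j(x,\sigma)\le\big(1+2\pi|x-y|\,|a_j(\sigma)|\big)\,o_j(y,\sigma).
\end{equation}
In particular, $o_j(x,\sigma)\le8\,o_j(y,\sigma)$ if $|x-y|\,|\sigma|\le1$.

For a function $m$ of $t=(t_1,t_2,t_3)$ set
$$T[m](x):=\int m\,d(\mu_1^x\otimes\mu_2^x\otimes\mu_3^x).$$
All the symbols $m$ used below are bounded and vanish for large $|t_3-t_1|$, so the integral converges.

Fix an even function $\theta\in C^\infty(\R)$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\chi(u):=\theta(u/16)$ and $\psi(u):=(\theta(u/2)-\theta(u))\one_{u>0}$. Then $\psi$ vanishes outside $(1,4)$ and $\sum_k\psi(2^{-k}u)=\one_{u>0}$. Define
$$K_k(t):=\psi\big(2^{-k}(t_2-t_1)\big)\,\chi\Big(2^{-k}\Big(t_3-\frac{t_1+t_2}2\Big)\Big)\qquad(k\in\Z),$$
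and write $K_J:=K_k$ if $J$ is a dyadic interval of length $2^{-k}$.

In the variables $\xi_1=a_1(t_1)$, $\xi_2=a_2(t_2)$ and $s=\xi_1+\xi_2-t_3$, we see that $T[K_k]$ is the inverse Fourier transform of a $C_c^\infty$ function of $s$. Hence $T[K_k]$ is integrable, and its integral is the value of that function at $s=0$. When $s=0$, the point $t_3$ lies between $t_1$ and $t_2$, so $K_k(t)=\psi(2^{-k}(t_2-t_1))$. By dominated convergence,
\begin{equation}\label{repr}
\Lambda_{\one_\Omega}=\lim_{R\to\infty}\sum_{|k|\le R}\int_\R T[K_k]\,dx=\lim_{R\to\infty}\lim_{R'\to\infty}\sum_{J\in\cJ_{R,R'}}\int_JT[K_J]\,dx .
\end{equation}
Here $\cJ_{R,R'}$ consists of the dyadic intervals $J\subset[-2^{R'},2^{R'})$ with $2^{-R}\le|J|\le2^R$.

A finite family $\cJ$ of dyadic intervals is \emph{convex} if it contains every dyadic $J'$ with $J\subset J'\subset J''$ for some $J,J''\in\cJ$. A \emph{tree} is a convex family with a largest element, called its \emph{top}. Every convex family is a disjoint union of trees with pairwise disjoint tops.

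For $t_0\in\R$ and a dyadic interval $J$ put
$$D(t_0):=\{t\in\R^3:\min_jt_j<t_0<\max_jt_j\},\qquad W_J:=\Big(t_0-\frac{100}{|J|},\,t_0+\frac{100}{|J|}\Big).$$
Note that $K_J\one_{D(t_0)}$ vanishes outside $W_J^3$. The following lemma is proved in Section~3.

\begin{lemma}\label{tree}
Let $\cT$ be a tree with top $I$, let $t_0\in\R$, and let $\sigma$ be an interval. Suppose that $o_j(x,\sigma\cap W_J)\le E_j$ for $j=1,2,3$, $J\in\cT$ and $x\in\overline J$. Then
$$\Big|\sum_{J\in\cT}\int_JT[K_J\one_{\sigma^3\cap D(t_0)}]\,dx\Big|\le CE_1E_2E_3|I|,$$
where $C$ depends only on $\theta$.
\end{lemma}

In the next three lemmas we fix a tree $\cT$ with top $I_0$ such that
\begin{equation}\label{norm}
\inf_JV_j<1\qquad(J\in\cT,\ j=1,2,3).
\end{equation}
A \emph{cut} is a pair $(I,t)$ with $I\in\cT$ and $t\in|I|^{-1}\Z$. Let $\cF$ be a finite set of cuts. The \emph{cells of $\cF$ over $J\in\cT$} are the components of
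$$\R\setminus\{t:(I,t)\in\cF\text{ for some }I\supset J\}.$$
Put
$$L(\cF):=\sum_{J\in\cT}\ \sum_{\sigma\text{ a cell over }J}\ \int_JT[K_J\one_{\sigma^3}]\,dx .$$
Call a cell $\sigma$ over $J$ \emph{long} if $|\sigma|>1/|J|$. Only long cells contribute to $L(\cF)$, because $t_2-t_1>1/|J|$ wherever $K_J\ne0$.

We say that $\cF$ is \emph{$n$-fine} if
$$o_j(x,\sigma\cap\tau)\le8\cdot2^{-n/r_j}\qquad(x\in\overline J,\ j=1,2,3)$$
for every $J\in\cT$, every long cell $\sigma$ over $J$, and every dyadic interval $\tau$ of length $1/|J|$. A finite set of cuts which contains an $n$-fine set is $n$-fine. By \eqref{move} and \eqref{norm}, the empty set is $0$-fine.

\begin{lemma}\label{select}
For every $n\ge1$ there is an $n$-fine set $\cF$ with $\sum_{(I,t)\in\cF}|I|\le6\cdot2^n|I_0|$.
\end{lemma}

\begin{proof}
Go through the intervals $J\in\cT$ in order of decreasing length. For an open dyadic interval $\tau$ of length $1/|J|$, select the pair $(J,\tau)$ if there are an interval $\sigma\subset\tau$, an index $j$ and a point $x\in\overline J$ such that
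\begin{itemize}
\item[(a)] $\sigma\cap\tau'=\emptyset$ for all selected pairs $(J',\tau')$ with $J'\supsetneq J$;
\item[(b)] $o_j(x,\sigma)>8\cdot2^{-n/r_j}$.
\end{itemize}
Attach one such $\sigma$ and $j$ to each selected pair. By \eqref{move}, $o_j(y,\sigma)>2^{-n/r_j}$ for every $y\in J$.

Fix $J\in\cT$. By (a), the intervals $\sigma$ attached to the selected pairs $(J',\tau')$ with $J'\supset J$ are pairwise disjoint. Choosing $y\in J$ with $V_j(y)<1$, we see that at most $2^n$ of these pairs have index $j$. Hence the sum of $\one_J$ over all selected pairs $(J,\tau)$ is at most $3\cdot2^n\one_{I_0}$.

Let $\cF$ consist of the cuts $(J,t)$, where $(J,\tau)$ is selected and $t$ is an endpoint of $\tau$. The bound for $\sum|I|$ follows. A long cell $\sigma$ over $J$ does not meet $\tau'$ for any selected pair $(J',\tau')$ with $J'\supset J$, since otherwise it would be contained in $\tau'$. If $\sigma\cap\tau$ violated the definition of $n$-fine, then it would satisfy (a) and (b). So $(J,\tau)$ would be selected although $\sigma$ meets $\tau$, which is impossible.
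\end{proof}

\begin{lemma}\label{onecut}
If $\cF$ is $n$-fine and $(I,t_0)$ is a cut, then
$$|L(\cF)-L(\cF\cup\{(I,t_0)\})|\le C2^{-n\rho}|I|.$$
\end{lemma}

\begin{proof}
Let $\cT'$ be the family of $J\in\cT$ such that $J\subset I$ and $t_0$ lies in a long cell $\sigma(J)$ of $\cF$ over $J$. Since cells shrink as $J$ shrinks, $\cT'$ is empty or is a tree with top $I$. The difference to be estimated equals
$$\sum_{J\in\cT'}\int_JT[K_J\one_{\sigma(J)^3\cap D(t_0)}]\,dx .$$
Obtain $\widetilde\sigma(J)$ from $\sigma(J)$ by moving the left endpoint to $-\infty$ if it is not in $W_J$, and the right endpoint to $+\infty$ if it is not in $W_J$. Then $\widetilde\sigma(J)\cap W_J=\sigma(J)\cap W_J$, so we may replace $\sigma(J)$ by $\widetilde\sigma(J)$ in the sum. As $\cF$ is $n$-fine,
$$o_j(x,\widetilde\sigma(J)\cap W_J)\le C2^{-n/r_j}\qquad(x\in\overline J,\ J\in\cT').$$

Follow a decreasing chain of intervals $J\in\cT'$. The window $W_J$ grows, so the left endpoint of $\widetilde\sigma(J)$ is nondecreasing. Suppose that it first becomes finite at $J_1$. Every later new value comes from a cut $(I',t)$ with $I'\subset J_1$. It is therefore a point of $|J_1|^{-1}\Z$ within distance $100/|J_1|$ to the left of $t_0$. So the left endpoint takes at most $102$ values along the chain. The same holds for the right endpoint, which is nonincreasing.

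Consequently, the subfamilies of $\cT'$ on which $\widetilde\sigma(J)$ is constant are convex. They split into trees, and each point of $I$ lies in at most $203$ of the tops. Now apply Lemma \ref{tree} to each of these trees.
\end{proof}

\begin{lemma}\label{local}
Under the assumption \eqref{norm}, $\big|\sum_{J\in\cT}\int_JT[K_J]\,dx\big|\le C|I_0|$.
\end{lemma}

\begin{proof}
The sum in question is $L(\emptyset)$. Let $\cF_0:=\emptyset$, and let $\cF_n$ be the union of $\cF_{n-1}$ and the $n$-fine set of Lemma \ref{select}. Adding the new cuts one at a time, we get from Lemma \ref{onecut}
$$|L(\cF_n)-L(\cF_{n+1})|\le C2^{-n\rho}2^n|I_0|\qquad(n\ge0).$$
This is summable, as $\rho>1$.

It remains to see that $L(\cF_n)\to0$. Since $\mu_1^0$ has compact support, there is a finite set $\cF_*$ of cuts such that no long cell of $\cF_*$ meets that support. Then $L(\cF_n\cup\cF_*)=0$, and Lemma \ref{onecut} gives $|L(\cF_n)|\le C2^{-n\rho}\sum_{(I,t)\in\cF_*}|I|\to0$.
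\end{proof}

We now remove the normalisation \eqref{norm}.

\begin{lemma}\label{global}
For every convex family $\cJ$ of dyadic intervals,
$$\Big|\sum_{J\in\cJ}\int_JT[K_J]\,dx\Big|\le C\int_\R\sup_{J\in\cJ}\Big(\one_J(x)\prod_{j=1}^3\inf_JV_j\Big)\,dx .$$
\end{lemma}

\begin{proof}
For $\mathbf n\in\Z^3$ let $\cJ_{\mathbf n}$ consist of those $J\in\cJ$ for which $2^{n_j-1}\le\inf_JV_j<2^{n_j}$ for $j=1,2,3$. The infima increase as $J$ shrinks, so $\cJ_{\mathbf n}$ is convex. Split it into trees with disjoint tops and apply Lemma \ref{local} to the functions $2^{-n_j}f_j$. The left-hand side is then at most
$$C\sum_{\mathbf n}2^{n_1+n_2+n_3}\Big|\bigcup_{J\in\cJ_{\mathbf n}}J\Big| .$$
For fixed $x$, the vectors $\mathbf n$ such that $x$ lies in some $J\in\cJ_{\mathbf n}$ are totally ordered coordinatewise. They therefore have distinct sums $n_1+n_2+n_3$, and the sum of $2^{n_1+n_2+n_3}$ over them is at most twice its largest term.
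\end{proof}

\begin{proof}[{\bf Proof of Theorem B}]
$(i)$ If $m$ is the indicator of a monotone set other than $\emptyset$ and $\R^2$, then \eqref{main} follows from \eqref{repr} and Lemma \ref{global}. If $m$ is constant, it follows from $|f_j|\le V_j$.

Let $m$ be real-valued with $\|m\|_V\le1$. Let $v(z)$ be the supremum of the sums $\sum|m(z_l)-m(z_{l-1})|$ over all chains ending at $z$. Then $v$ and $v-m$ are nondecreasing with respect to $\preceq$, and
\begin{equation}\label{jordan}
m=1+\int_0^1\one_{\{v>s\}}\,ds-\int_0^3\one_{\{v-m+1>s\}}\,ds .
\end{equation}
All these level sets are monotone, so \eqref{main} holds for $m$. For complex $m$, treat the real and imaginary parts separately.

$(ii)$ Identify $\R^2$ with the plane $\Pi:=\{\xi\in\R^3:\xi_1+\xi_2+\xi_3=0\}$. The trilinear form is the integral of $m\,\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\widehat{f_3}(\xi_3)$ over $\Pi$, and any two of the $\xi_j$ may serve as coordinates. The boundary of a convex set is null, so by dominated convergence we may assume that $m=\one_\Omega$ with $\Omega$ nonempty, compact and convex.

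For each of the six ordered pairs $(j,l)$ with $j\ne l$, put
$$\Gamma_{jl}:=\{\xi\in\Pi:\xi_j\le0\le\xi_l\},\qquad\Omega_{jl}:=\Omega+\Gamma_{jl}.$$
The set $\Omega_{jl}$ is closed and convex, and it is monotone in the coordinates $(\xi_j,\xi_l)$. By $(i)$ and a permutation of the three functions, \eqref{main} holds for its indicator. Let $I_j$ be the image of $\Omega$ under $\xi\mapsto\xi_j$, and let $H:=\{\xi\in\Pi:\xi_j\in I_j,\ j=1,2,3\}$. We claim that
\begin{equation}\label{hexagon}
\one_\Omega=\one_H\Big(\sum_{j\ne l}\one_{\Omega_{jl}}-5\Big).
\end{equation}

This is clear on $\Omega$ and off $H$. Let $z\in H\setminus\Omega$. The linear functionals $\lambda$ on $\Pi$ with $\lambda(z)>\max_\Omega\lambda$ form a nonempty convex cone $Z$. As $z\in H$, this cone contains neither $0$ nor any of the six functionals $\pm\xi_j$. The rays through these functionals divide the dual plane into six sectors, so $Z$ lies in the interior of exactly one sector. Each sector is spanned by $\xi_j$ and $-\xi_l$ for one pair $(j,l)$, and it consists of the functionals which are nonpositive on $\Gamma_{jl}$. By the separation theorem, $z\notin\Omega_{jl}$ if and only if $Z$ meets that sector. Thus $z$ belongs to exactly five of the sets $\Omega_{jl}$, which proves \eqref{hexagon}.

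Finally, approximate $\one_H$ by $\prod_j\phi_j(\xi_j)$, where $\phi_j$ is the convolution of $\one_{I_j}$ with a smooth, compactly supported probability density. Since $\phi_j$ is an average of indicators of intervals, the function $g_j:=(\phi_j\widehat{f_j})^\vee\in\cS_0$ satisfies $\cV_{r_j}g_j\le\cV_{r_j}f_j$. Apply \eqref{main} to $g_1,g_2,g_3$ for each of the seven terms in the bracket in \eqref{hexagon}, and pass to the limit.
\end{proof}

\begin{proof}[{\bf Proof of Theorem A}]
$(ii)$ Put $r_j:=q_j'$. Then $r_j>2$, $r_j'<p_j$ and $\sum1/r_j=3-\sum1/q_j>1$. By Theorem B, H\"older's inequality and Theorem \ref{VC},
$$\Big|\int B_m(f_1,f_2)f_3\,dx\Big|\le C\prod_{j=1}^3\|\cV_{r_j}f_j\|_{L^{p_j}(w_j)}\le C\prod_{j=1}^3\|f_j\|_{L^{p_j}(w_j)} .$$
The space $\cS_0$ is dense in each $L^{p_j}(w_j)$, and the dual of $L^{p_3}(w_3)$ is $L^p(w_3^{1-p})$. Since $w_3^{1-p}=w_1^{p/p_1}w_2^{p/p_2}$, the assertion follows.

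$(i)$ At most one of $p_1,p_2,p_3$ is smaller than $2$, so $\sum_j\max(1/2,1/p_j)<2$. Apply $(ii)$ with $w_j=1$ and with $q_j$ slightly smaller than $\min(2,p_j)$.
\end{proof}

\section{Proof of Lemma \ref{tree}}

We may assume that $E_j=1$ and restrict all the measures $\mu_j^x$ to $\sigma$. We may also assume that $t_0=0$ and $a_j(0)=0$. Indeed, translate $t$ by $t_0$, subtract $a_j(t_0)$ from $a_j$, and multiply $\mu_j^x$ by $e(-xa_j(t_0))$; the product of these three factors is $1$. The relations \eqref{mod}, \eqref{parts} and \eqref{move} remain valid.

Let $|I|=2^{-k_0}$. For $k\ge k_0$ let $G_k$ be the union of the intervals $J\in\cT$ of length $2^{-k}$. These sets decrease, $G_{k_0}=I$, and $G_k=\emptyset$ for large $k$. The hypothesis now reads
\begin{equation}\label{hyp}
o_j\big(x,(-100\cdot2^k,100\cdot2^k)\big)\le1\qquad(x\in\overline{G_k}).
\end{equation}
For a sequence of symbols $m_k$ put $\Sigma(m_k):=\sum_{k\ge k_0}\int_{G_k}T[m_k]\,dx$. We have to show that $|\Sigma(K_k\one_{D(0)})|\le C|I|$.

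We need two simple tools. The first is a count of boundary points, of a kind which is standard for convex trees.

\begin{lemma}\label{boundary}
Let $I=H_{k_0}\supset H_{k_0+1}\supset\cdots$, where $H_k$ is a union of dyadic intervals of length $2^{-k}$. Then $\sum_k2^{-k}\#\partial H_k\le8|I|$.
\end{lemma}

\begin{proof}
Let $H_{l-1}\setminus H_l$ consist of $n_l$ dyadic intervals of length $2^{-l}$. Then $\sum_l2^{-l}n_l\le|I|$ and $\#\partial H_k\le2+2\sum_{l\le k}n_l$. Multiply by $2^{-k}$ and sum over $k$.
\end{proof}

A \emph{box} is a product $B=B_1\times B_2\times B_3$ of bounded intervals. A symbol is \emph{simple of order $k$} if it has the form $\one_B(t)\Phi(2^{-k}t)$, where $B$ is a box in $(-100\cdot2^k,100\cdot2^k)^3$ and $\Phi$ is smooth. Only finitely many functions $\Phi$, all built from $\theta$, will occur. Put
$$\omega(t):=a_1(t_1)+a_2(t_2)+a_3(t_3).$$

\begin{lemma}\label{symbol}
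Let $m=\one_B\Phi(2^{-k}\cdot)$ be simple of order $k$, or let $m=\one_B$ for a box with $|a_j|\le100\cdot2^k$ on $B_j$ for each $j$. Then
$$|T[m](x)|\le C\prod_jo_j(x,B_j).$$
If, moreover, $|\omega|\ge2^{k-3}$ wherever $m\ne0$, then $T[m]$ has a primitive $F$ with
$$|F(x)|\le C2^{-k}\prod_jo_j(x,B_j)\qquad(x\in\R).$$
\end{lemma}

\begin{proof}
In the first case we may assume that $\Phi$ has compact support. By Fourier inversion, $m$ is then a superposition, with rapidly decreasing density, of the products $\one_B\prod_je(2^{-k}y_jt_j)$, $y\in\R^3$. The first estimate follows from \eqref{parts}. In the second case it is immediate.

By \eqref{mod}, the function $F:=(2\pi i)^{-1}T[m/\omega]$ is a primitive of $T[m]$. We have $m/\omega=2^{-k}m\,\eta(2^{-k}\omega)$, where $\eta\in C_c^\infty(\R)$ is fixed and $\eta(s)=1/s$ for $1/8\le|s|\le300$. Write
$$\eta(2^{-k}\omega(t))=\int\widehat\eta(z)\prod_je(2^{-k}za_j(t_j))\,dz .$$
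The $j$-th factor has variation at most $C|z|$ on $B_j$, so \eqref{parts} applies again.
\end{proof}

Call a simple symbol of order $k$ \emph{separated} if $|\omega|\ge2^{k-3}$ wherever it is nonzero. Lemmas \ref{boundary} and \ref{symbol}, together with \eqref{hyp}, have the following consequences.
\begin{itemize}
\item[(S)] If each $m_k$ is a sum of at most ten separated simple symbols of order $k$, then $|\Sigma(m_k)|\le C\sum_k2^{-k}\#\partial G_k\le C|I|$.
\item[(T)] If, for every $k$, both $q_k$ and $q_{k+1}$ are simple of order $k$, then we have $|\Sigma(q_{k+1}-q_k)|\le C|I|$.
\end{itemize}
For (T), let $x\in I$ and let $\kappa$ be the least integer $k\ge k_0$ with $x\notin G_k$. The sum over $k$ at the point $x$ telescopes to $T[q_\kappa](x)-T[q_{k_0}](x)$, and this is bounded because $x\in G_{\kappa-1}$.

Since $K_k$ vanishes unless $t_1<t_2$, only three parts of $D(0)$ matter:
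$$\{t_1<0<t_2\},\qquad\{t_1,t_2<0<t_3\},\qquad\{t_3<0<t_1,t_2\}.$$
We treat them in turn. In each step all symbols are restricted to the part under consideration.

\medskip
\emph{Step 1: the part $t_1<0<t_2$.} Put $q_k:=\theta(2^{-k}(t_2-t_1))\chi(2^{-k}t_3)$. The symbol $K_k-(q_{k+1}-q_k)$ is simple of order $k$ and vanishes unless $|t_1|,|t_2|\le4\cdot2^k$. It also vanishes when $|t_3|\le12\cdot2^k$, since all the factors $\chi$ then equal $1$. Where it is nonzero we thus have $|\omega|\ge4\cdot2^k$. By (S) and (T), this part contributes at most $C|I|$.

\medskip
\emph{Step 2: reduction of the part $t_1,t_2<0<t_3$ to boxes.} Put $u_j:=|t_j|$, $\alpha(u):=-a_1(-u)$ and $\beta(u):=-a_2(-u)$. The functions $\alpha,\beta$ are increasing, $\alpha(u)+\beta(u)=u$, and
\begin{equation}\label{omega}
|\omega|=\alpha(u_1)+\beta(u_2)+u_3 .
\end{equation}
In particular, $|\omega|\ge u_2+u_3$ if $u_1\ge u_2$. Define
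\begin{gather*}
R_k:=\{u_2,u_3\le2^k\},\qquad P_k:=R_k\cap\{u_1\le2^k\},\qquad A_k:=R_k\cap\{2^k<u_1\le2^{k+1}\},\\
q_k:=\theta\big(2^{-k}(u_1-u_2)\big)\one_{R_k\setminus P_k}.
\end{gather*}
On $R_k$ we have $K_k=\theta(2^{-k-1}(u_1-u_2))-\theta(2^{-k}(u_1-u_2))$. Considering separately the cases $u_1\le2^k$, $2^k<u_1\le2^{k+1}$ and $u_1>2^{k+1}$, we find that $K_k=\one_{A_k}+q_{k+1}-q_k$ on $R_k$. Therefore
$$K_k=\one_{A_k}+(q_{k+1}-q_k)+(K_k-q_{k+1})\one_{R_k^c}.$$
Both $K_k$ and $q_{k+1}$ vanish unless $u_1>u_2$, and $u_2+u_3>2^k$ off $R_k$. So the last term is a sum of four separated simple symbols of order $k$. By (S) and (T), it remains to estimate $\Sigma(\one_{A_k})$.

By \eqref{omega}, $|\omega|\ge\alpha(2^k)$ on $A_k$. The set $P_{k+1}\setminus(P_k\cup A_k)$ is a union of two boxes on which $u_2>2^k$ or $u_3>2^k$, so $|\omega|\ge\beta(2^k)$ there. Put $\epsilon_k:=1$ if $\beta(2^k)\ge2^{k-1}$, and $\epsilon_k:=0$ otherwise. In either case (S) applies to
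$$\one_{A_k}-\epsilon_k(\one_{P_{k+1}}-\one_{P_k}).$$
Writing $b_k:=T[\one_{P_k}]$, we are left with $\sum_k\epsilon_k\int_{G_k}(b_{k+1}-b_k)\,dx$. For $x\in I$ and $\kappa$ as above,
$$\sum_{k_0\le k<\kappa}\epsilon_k(b_{k+1}-b_k)=\epsilon_{\kappa-1}b_\kappa-\epsilon_{k_0}b_{k_0}+\sum_{k_0<k<\kappa}(\epsilon_{k-1}-\epsilon_k)b_k .$$
The first two terms on the right are bounded at $x$, by \eqref{hyp}. Let $s_1<\dots<s_N$ be the integers $k>k_0$ with $\epsilon_k\ne\epsilon_{k-1}$ and $G_k\neq\emptyset$. The numbers $\epsilon_{s_l-1}-\epsilon_{s_l}=\pm1$ alternate in sign. So it suffices to prove, when $N\ge1$, that
\begin{equation}\label{alt}
\Big|\sum_{l=1}^N(-1)^l\int_{G_{s_l}}b_{s_l}\,dx\Big|\le C|I| .
\end{equation}

\emph{Step 3: proof of \eqref{alt}.} Let $s$ be one of the $s_l$. One of $\alpha,\beta$ is at least $2^{s-1}$ at $2^s$, and the other is at least $2^{s-2}$ at $2^{s-1}$. Hence $\alpha(2^s),\beta(2^s)\ge2^{s-2}$. Define the boxes
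$$U_k:=\{\alpha(u_1)\le2^{k-2},\ \beta(u_2)\le2^{k-2},\ u_3\le2^{k-2}\},$$
and put $v_k:=T[\one_{U_k}]$. Then $U_s\subset P_s$, and $P_s\setminus U_s$ is a union of three boxes on which $|\omega|>2^{s-2}$. By (S), we may replace $b_{s_l}$ by $v_{s_l}$ in \eqref{alt}.

For $k_0\le k\le s_N$ let $s(k)$ be the least $s_l\ge k$. Let $H_k$ be the union of the dyadic intervals of length $2^{-k}$ which meet $G_{s(k)}$, and put $H_k:=\emptyset$ for $k>s_N$. These sets satisfy the assumptions of Lemma \ref{boundary}, and $H_{s_l}=G_{s_l}$.

Every $x\in\overline{H_k}$ is within distance $2^{-k}$ of a point $y\in G_{s(k)}$. Let $B_j$ be the $j$-th side of $U_k$. Since $U_k\subset U_{s(k)}\subset P_{s(k)}$, we have $o_j(y,B_j)\le1$ by \eqref{hyp}. Since $|a_j(B_j)|\le2^{k-2}$, it follows from \eqref{move} that $o_j(x,B_j)\le3$. Thus $|v_k|\le27$ on $H_k$. Moreover, $U_k\setminus U_{k-1}$ is a union of three boxes on which $|\omega|>2^{k-3}$. Lemma \ref{symbol} therefore gives
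$$\Big|\int_{H_k}(v_k-v_{k-1})\,dx\Big|\le C2^{-k}\#\partial H_k .$$
Put $\nu_k:=\int_{H_k}v_k\,dx$. Then $|\nu_k|\le27|I|$, and by Lemma \ref{boundary}
$$\sum_{k_0<k\le s_N}|\nu_k-\nu_{k-1}|\le\sum_{k>k_0}\big(C2^{-k}\#\partial H_k+27|H_{k-1}\setminus H_k|\big)\le C|I| .$$
Grouping consecutive terms, we obtain $|\sum_l(-1)^l\nu_{s_l}|\le C|I|$. This proves \eqref{alt}.

\medskip
\emph{Step 4: the part $t_3<0<t_1,t_2$.} The symbol $K_k$ is invariant under the map $(t_1,t_2,t_3)\mapsto(-t_2,-t_1,-t_3)$. So Steps 2 and 3 apply with $u_1:=t_2$, $u_2:=t_1$, $u_3:=-t_3$, $\alpha:=a_2$ and $\beta:=a_1$. This completes the proof of Lemma \ref{tree}.\qed

\section{An analogue of Theorem A for $p\le1$}

The obstruction at $p=1$ described in Section 1 comes from boundaries parallel to the line $\xi_1+\xi_2=0$. It disappears for symbols in $V(\R^2)$, and we reach all the finite exponents of Theorem \ref{LT}.

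\begin{thC}
Let $1<p_1,p_2<\infty$ and $p>2/3$. There is a constant $C$, depending only on $p_1$ and $p_2$, such that
$$\|B_m(f_1,f_2)\|_p\le C\|m\|_V\|f_1\|_{p_1}\|f_2\|_{p_2}\qquad(m\in V(\R^2),\ f_1,f_2\in\cS_0).$$
\end{thC}

\begin{proof}[{\bf Proof of Theorem C}]
By Theorem A and the multilinear Marcinkiewicz interpolation theorem \cite{Ja}, it suffices to prove the corresponding weak type estimates for $2/3<p<2$. Since $p>2/3$, we can choose $r_j>\max(2,p_j')$, $j=1,2$, with $1/r_1+1/r_2>1/2$. We then choose $r_3>2$ with $\sum1/r_j>1$.

Let $E$ be a bounded set of positive measure. It is enough to find $E'\subset E$ with $|E'|\ge|E|/2$ such that
$$|\Lambda_m|\le C\|m\|_V\|f_1\|_{p_1}\|f_2\|_{p_2}|E|^{1-1/p}\qquad\text{whenever }|f_3|\le\one_{E'}.$$
By dilation and homogeneity we may assume that $|E|=\|f_1\|_{p_1}=\|f_2\|_{p_2}=1$. By Theorem \ref{VC} there is a constant $C_0$ such that the closed set
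$$F:=\{V_1\le C_0\}\cap\{V_2\le C_0\}$$
satisfies $|F^c|\le1/2$. Put $E':=E\cap F$, and let $f_3\neq0$ with $|f_3|\le\one_{E'}$. Then $\widehat{f_3}$ is smooth, and $\|V_3\|_2\le C$ by Theorem \ref{VC}, so Section 2 applies.

The set $E'$ does not depend on $m$, and constant symbols are trivial because $|f_1f_2|\le C_0^2$ on $F$. By \eqref{jordan}, we may thus take for $m$ the indicator of a monotone set and use \eqref{repr}.

The intervals $J\in\cJ_{R,R'}$ which meet $F$ form a convex family. By Lemma \ref{global}, their contribution is at most
$$C\int\min(V_1,C_0)\min(V_2,C_0)\,V_3\,dx\le C\Big(\int(V_1V_2)^p\,dx\Big)^{1/2}\|V_3\|_2\le C .$$

For the other intervals we use the single-scale estimate
\begin{equation}\label{tail}
|T[K_k](x)|\le C\big(1+2^k\dist(x,F)\big)^{-2}.
\end{equation}
Each such interval lies in a component $Q$ of $F^c$. Granting \eqref{tail}, their total contribution is at most
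$$C\sum_Q\ \sum_{2^{-k}\le|Q|}\int_Q\big(1+2^k\dist(x,\partial Q)\big)^{-2}dx\le C\sum_Q|Q|\le C .$$

It remains to prove \eqref{tail}. We use only that $|f_3|\le\one_F$ and that $V_1,V_2\le C_0$ on $F$, so by dilation we may assume that $k=0$. Put $\delta:=\dist(x,F)$ and $\sigma_n:=(n-100,n+100)$. Take $\phi\in C_c^\infty(-1,1)$ with $\sum_n\phi(\cdot-n)=1$. Then
$$K_0(t)=\sum_{n\in\Z}\Phi(t_1-n,t_2-n,t_3-n)\,\phi(t_3-n),$$
where $\Phi(t):=K_0(t)\theta(t_3)$ is smooth and supported in $\sigma_0^3$. Fourier inversion and \eqref{parts} give
$$|T[K_0](x)|\le C\int_{\R^3}|\widehat\Phi(y)|(1+|y|)^2\sum_no_1(x,\sigma_n)\,o_2(x,\sigma_n)\,|z_n(y_3)|\,dy,$$
where
$$z_n(y_3):=\int\phi(t-n)e(y_3t)\,d\mu_3^x(t)=\int f_3(s)\,\phi^\vee(s-x+y_3)\,e(n(s-x+y_3))\,ds .$$

Compare $x$ with a nearest point of $F$ by means of \eqref{move}. Since the intervals $\sigma_n$ have bounded overlap, we get
$$\big\|(o_j(x,\sigma_n))_n\big\|_{\ell^{r_j}}\le C(1+\delta)\qquad(j=1,2).$$
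Up to unimodular factors, the numbers $z_n(y_3)$ are the Fourier coefficients of the $1$-periodisation of $f_3\,\phi^\vee(\cdot-x+y_3)$. As $|f_3|\le\one_F$, this periodisation is bounded by $C(1+|y|)^4(1+\delta)^{-4}$. By Bessel's inequality, the same bound holds for $\|(z_n(y_3))_n\|_{\ell^2}$. Since $1/r_1+1/r_2+1/2>1$, H\"older's inequality in $n$ yields \eqref{tail}.
\end{proof}

We do not know whether the estimate for an individual strictly convex set, such as the disc, extends to some $p\le1$.

\end{document}
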